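# Unconditional bases from unconditional decompositions: the role of the block dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Casazza and Kalton proved that a Banach space with local unconditional structure and an unconditional decomposition into blocks of dimension at most $N$ has an unconditional basis formed from bases of the blocks. We show that the basis constant can be taken to be $\exp(N^{1/2+o(1)})$, and that for complex scalars the exponent $1/2$ is optimal. We also show that the bound on the dimensions cannot be relaxed at all. For every unbounded sequence $(d_n)$, some complemented subspace of a space with an unconditional basis is the unconditional sum of Euclidean spaces of dimensions $d_n$ and has no unconditional basis.

## 1. Introduction

Suppose that a real or complex Banach space $X$ has an unconditional finite-dimensional decomposition (UFDD) $(E_n)$. One would like to obtain an unconditional basis of $X$ by choosing a basis in each block. This may be impossible even for two-dimensional blocks: Johnson, Lindenstrauss and Schechtman [6] showed that the Kalton–Peck space fails Gordon–Lewis local unconditional structure (l.u.st.) [4]. Casazza and Kalton [1, Theorem 3.8] proved that this is the only obstruction when $\sup_n\dim E_n<\infty$. Their proof uses a compactness argument and gives no estimate. Later quantitative work [3] concerns the growth of the l.u.st. constant itself.

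We determine how the basis constant depends on the dimension of the blocks, and whether a bound on that dimension is needed. Let $U(N,\Lambda)$ be the best basis constant that can be guaranteed when the decomposition is 1-unconditional, $\dim E_n\le N$, and the l.u.st. constant is at most $\Lambda$. In Sections 3 and 4 we prove, over either field, that
$$U(N,\Lambda)\le \exp\big(C\sqrt N\,\log^C(3N\Lambda)\big)$$
(Theorem 4.3). In Section 5 we show that for every $\Lambda>1$ and all large $N$,
$$U(N,\Lambda)\ge \exp(c_\Lambda N^{1/2})\ \ \text{over }\mathbb C,\qquad U(N,\Lambda)\ge \exp(c_\Lambda N^{1/4})\ \ \text{over }\mathbb R$$
(Theorem 5.4). These lower bounds apply to all bases, whether or not they respect the blocks. Thus $\log U(N,\Lambda)=N^{1/2+o(1)}$ in the complex case. We do not determine the exponent in the real case.

The same example shows that the Casazza–Kalton theorem fails for every unbounded sequence of dimensions, even with Euclidean blocks (Theorem 5.5). In particular it gives a complemented subspace of a space with an unconditional basis which is not isomorphic to a Banach lattice. For general Banach lattices, a nonseparable counterexample to the complemented subspace problem was found by de Hevia, Martínez-Cervantes, Salguero-Alarcón and Tradacete [5]. We understand that A. Acuaviva has recently announced a counterexample for unconditional bases. We have not been able to consult that work, and we claim no priority for the bare existence of such a subspace.

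Several ideas come from other subjects. Diagonalizing a compressed multiplication operator goes back to Kivelson [9]. The averaging of eigenvalues is of the kind used for random Schrödinger operators, and Lemma 3.1 uses the region growing of Leighton and Rao [10]. The example rests on the principle that a nonzero Chern number prevents the existence of a localized Wannier basis; see Thouless [14] and, without periodicity, [11, 12].

## 2. Preliminary results

The letters $C,c$ denote positive absolute constants, which may change from line to line. Unconditional constants refer to multipliers of modulus at most one, and $\operatorname{ubc}X$ is the infimum of these constants over all bases of $X$.

We write $\operatorname{lust}X$ for the infimum of those $\Lambda$ such that the inclusion of each finite-dimensional subspace of $X$ factors as $BA$, with $\|A\|\|B\|\le\Lambda$, through a finite-dimensional space with a 1-unconditional basis. A $\Lambda$-complemented subspace of a space with a 1-unconditional basis has $\operatorname{lust}\le\Lambda$. Any UFDD becomes 1-unconditional after renorming.

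The first lemma reduces the problem to a single block. Its first estimate comes from [6] and [1, Lemma 3.2].

**Lemma 2.1.** *Let $(E_n)$ be a 1-UFDD of $X$ with $\dim E_n\le N$, let $\operatorname{lust}X<\Lambda$, and fix $j$. For $n\le j$ there are submultiplicative norms $\|\cdot\|_n$ on $\mathcal L(E_n)$, with $\|I\|_n=1$, such that:*

1. *$\|T_1\oplus\dots\oplus T_j\|\le 2\max_n\|T_n\|_n$;*
2. *$I_{E_n}$ is a sum of at most $3N^2$ rank-one operators, each of $\|\cdot\|_n$-norm at most $8N^2\Lambda$.*

*Proof.* Factor the inclusion of $E_1+\dots+E_j$ as $BA$ through a 1-unconditional basis $(e_k)$, with $\|A\|\|B\|\le\Lambda$. Let $Q_n$ be the projection onto $E_n$, and put $A_{nk}=Q_nB(e_k^*\otimes e_k)A|_{E_n}$. Then $\sum_kA_{nk}=I_{E_n}$. The Cauchy–Schwarz and Khintchine inequalities give
$$\sum_{n,k}|x^*(A_{nk}Q_nx)|\le\Big\langle\Big(\sum_n|AQ_nx|^2\Big)^{1/2},\Big(\sum_n|B^*Q_n^*x^*|^2\Big)^{1/2}\Big\rangle\le3\Lambda\|x\|\|x^*\|.$$

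Let $Z_n$ consist of the operators $\sum_k\alpha_kA_{nk}+S$ with $|\alpha_k|\le1$ and $\|S\|\le1/j$. A direct sum of members of the sets $Z_n$ has norm at most $4\Lambda$. Take as unit ball of $\|\cdot\|_n$ the closed absolutely convex hull of all products of $r\ge0$ members of $Z_n/(8\Lambda)$. By convexity it suffices to check (1) when each $T_n$ is such a product. Grouping the indices $n$ according to $r$ gives the bound $\sum_r2^{-r}=2$.

For each norm-one functional $\phi$ on $(\mathcal L(E_n),\|\cdot\|_n)$ we have $\sum_k|\phi(A_{nk})|\le8\Lambda$. An Auerbach basis then gives $\sum_k\|A_{nk}\|_n\le8N^2\Lambda$, and (2) follows from Carathéodory's theorem. ∎

The *content* of a subset of $\mathbb C$ is the infimum of the sums of the radii of discs covering it. The next lemma is a form of Cartan's estimate.

**Lemma 2.2.** *Let $\gamma,t\ge1$ and $0<\tau<1$.*

(a) *Suppose $f$ is holomorphic on the unit disc, $|f|\le e^\gamma$ and $|f(0)|\ge e^{-\gamma}$. Then $|f|\ge e^{-C\gamma t/\tau}$ on $\{|\zeta|\le1-\tau\}$ outside a set of content $e^{-t}$.*

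(b) *Suppose $\Phi$ is holomorphic on $\{w\in\mathbb C^n:|w|_\infty<10\}$, $|\Phi|\le e^\gamma$, and $|\Phi(w^1)|\ge e^{-\gamma}$ for some $w^1$ with $|w^1|_\infty\le1$. Then $|\Phi|\ge e^{-C\gamma t}$ on $[-1,1]^n$ outside a set of measure $C^ne^{-t}$.*

*Proof.* (a) Write $e^{-\gamma}f$ as a Blaschke product times a zero-free function bounded by one. The zeros $b$ satisfy $\sum\log(1/|b|)\le2\gamma$. On $|\zeta|\le1-\tau$ the zero-free factor has modulus at least $e^{-4\gamma/\tau}$, by Harnack's inequality. A Blaschke factor with $|b|>1-\tau/2$ has modulus at least $e^{-C(1-|b|)/\tau}$ there.

At most $4\gamma/\tau$ zeros remain, and each of their factors has modulus at least $|\zeta-b|/2$. To these we apply Cartan's lemma: a monic polynomial of degree $n$ has modulus at least $(\delta/2e)^n$ outside a set of content $\delta$.

(b) Write $w^1=a+ib$ with $a,b$ real. Applying (a) to $\zeta\mapsto\Phi(a+(i+4\zeta)b)$ gives a real point $w^2\in[-2,2]^n$ with $|\Phi(w^2)|\ge e^{-C\gamma}$. Now apply (a) to $\zeta\mapsto\Phi(w^2+6\zeta y)$ for each real $y$ with $|y|_\infty=1$, and integrate in polar coordinates about $w^2$. ∎

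For a simple eigenvalue $\mu$ of a matrix, $Q_\mu$ denotes its spectral projection.

**Lemma 2.3.** *Let $T,B$ be $N\times N$ matrices such that $T+sB$ has simple spectrum for some $s$. If $\Sigma\subset\mathbb C$ has content at most $\delta$, then*
$$\int_{\mathbb R}\ \sum_{\mu\in\Sigma\cap\operatorname{sp}(T+sB)}|\operatorname{tr}BQ_\mu|\,ds\le4N^2\delta .$$

*Proof.* Apart from finitely many $s$, the eigenvalues are simple and locally analytic, with $\mu'=\operatorname{tr}BQ_\mu$. Fix a real $a$. A pair $(s,b)$ for which $a+ib$ is a simple eigenvalue with $\operatorname{Re}\mu'\ne0$ is a nondegenerate solution of the two real equations
$$\det(T+sB-a-ib)=0.$$
Bézout's theorem allows at most $N^2$ such pairs. The projection of $\Sigma$ on the real axis has length at most $2\delta$, so a change of variables gives $\int\sum_{\mu\in\Sigma}|\operatorname{Re}\mu'|\,ds\le2N^2\delta$. The imaginary part is handled in the same way. ∎

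## 3. Cutting a projection into pieces

Until Theorem 4.3 we fix an $N$-dimensional space $E$, a submultiplicative norm on $\mathcal L(E)$ with $\|I\|=1$, and an expansion
$$I=\sum_{x\in M}A_x,\qquad A_xv=u_x(v)v_x,$$
into $m=|M|$ rank-one operators. Choose $L\ge\max(100,m)$ so that $\|A_x\|\le a:=L/m$ for all $x$, and put $\lambda=\log L$. Note that $N\le m$. We call a number *moderate* if it is at most $\lambda^C$.

For $T\in\mathcal L(E)$ let $\hat T=(u_x(Tv_y))_{x,y\in M}$. Then $P=\hat I$ is an idempotent of rank $N$, and $T\mapsto\hat T$ is an algebra isomorphism onto the matrices $S$ with $S=PSP$. For $F\subset M$, let $\chi_F$ be the coordinate projection.

Put $d(x,x)=0$, and for $x\ne y$ define
$$e^{-d(x,y)}=a^{-1}\max_{\|T\|\le1}|u_x(Tv_y)|.$$
We have $u_x(Tv_y)u_y(T'v_z)=u_x(TA_yT'v_z)$ and $|u_x(Tv_x)|=|\operatorname{tr}TA_x|\le a\|T\|$. Hence $d$ satisfies the triangle inequality, although it need not be symmetric or nonnegative. Diameters will refer to the pseudometric $\rho(x,y)=d(x,y)+d(y,x)$.

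A *weight* is a function $h:M\to\mathbb R$ with $h(x)-h(y)\le d(x,y)$ for all $x,y$. The set $H$ of weights is convex, and it is closed under maxima, minima and addition of constants. It contains $d(\cdot,y)$ and $-d(y,\cdot)$.

For $h\in H$, give $\mathbb C^M$ the Hilbert norm $\|e^hv\|_2$, and let $\|\cdot\|_h$ be the corresponding operator norm. Then
$$|P_{xy}|\le ae^{-d(x,y)},\qquad \|P\|_h\le L,\qquad \|T\|\le L^2\sup_{h\in H}\|\hat T\|_h. \tag{1}$$
For the last inequality, write $T=\sum_{x,y}\hat T_{xy}\,u_y\otimes v_x$. The weight $h=d(\cdot,y)$ gives $|\hat T_{xy}|e^{d(x,y)}\le\|\hat T\|_h$. Moreover $e^{-d(x,y)}u_y\otimes v_x$ is either $A_x$ or $a^{-1}A_xT'A_y$ with $\|T'\|\le1$, so its norm is at most $a$.

Say that $h$ is *adapted* to $\psi:M\to\mathbb R$ if
$$h(x)-h(y)+|\psi(x)-\psi(y)|\le d(x,y)\qquad(x,y\in M).$$

**Lemma 3.1.** *Let $S\ge1$ and $\Delta=24S(\lceil\log_2m\rceil+1)$. If $F\subset M$ has diameter greater than $\Delta$, there is $\psi:M\to[0,S]$ such that:*

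1. *every $h\in H$ is within $\Delta$, uniformly on $M$, of a weight adapted to $\psi$;*
2. *for $0<t<S$, both $F\cap\{\psi<t\}$ and $F\cap\{\psi\ge t\}$ are nonempty, and each has either at most $\frac{31}{32}|F|$ points or diameter at most $\Delta$.*

*Proof.* Let $s\ge\Delta/4$ be least such that some closed $\rho$-ball of radius $s$, centered at a point $x_0\in F$, contains at least $|F|/4$ points of $F$. Put
$$F_0=\{x\in F:\rho(x,x_0)\le2s\},\qquad h_2=-d(x_0,\cdot),\qquad d'(x,y)=d(x,y)-h_2(x)+h_2(y).$$
Then $d'\ge0$, $d'(x,x_0)=\rho(x,x_0)$, and $d'(x,y)+d'(y,x)=\rho(x,y)$.

We first find $V\subset F_0$ and $r\le s$ such that $|V|\ge|F|/32$ and the set $\{x\in F:d'(x,V)<r\}$ either omits at least $|F|/32$ points of $F$ or has diameter at most $\Delta$.

If $s=\Delta/4$ or $|F_0|\le\frac34|F|$, take $r=s$ and $V=\{x\in F:\rho(x,x_0)\le s\}$. The set in question is then contained in $F_0$.

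Otherwise, put $r=s/(3\lceil\log_2m\rceil+3)$. For $x\in F_0$ consider the out-balls $\{y:d'(x,y)\le t\}$ and the in-balls $\{y:d'(y,x)\le t\}$. By minimality of $s$, the two balls of radius $s/3$ have fewer than $|F_0|/3$ common points in $F_0$. So one of the two types, say $B_t$, satisfies $|F_0\cap B_{s/3}|\le\frac23|F_0|$.

Start with $R=F_0$. Pick $x\in R$, and then $t\in\{0,r,2r,\dots\}$ with $t+r\le s/3$ and $|R\cap B_{t+r}|\le2|R\cap B_t|$. Call $R\cap B_t$ a *core*, and delete $B_{t+r}$ from $R$. Repeat until $|R|\le\frac56|F_0|$.

At the end $|R|>|F_0|/6$. The cores of one of the two types form a set $O$ with $|O|\ge|F_0|/24\ge|F|/32$. For in-balls we have $d'(R,O)\ge r$ and take $V=O$. For out-balls we have $d'(O,R)\ge r$ and take $V=R$.

Now put
$$h_1=\min_{v\in V}\big(d(\cdot,v)+h_2(v)\big)\in H,\qquad g=h_1-h_2=d'(\cdot,V).$$
Let $\varepsilon=S/r\le\frac12$ and $\psi=\varepsilon\min(g,r)$. Then (2) holds.

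For (1), normalize $h(x_0)=0$. Then $h\ge h_2$. On $V$ we have $h-h_2\le2s$, and therefore $h_1\ge h-2s$ everywhere. Define
$$\tilde h_1=\min(h_1,h+s),\qquad \tilde h_2=\max(h_2,h-3s).$$
Their difference is
$$\tilde g=\min(g,\ h_1-h+3s,\ h-h_2+s,\ 4s),$$
and the last three terms are at least $s\ge r$. Hence $\psi=\varepsilon\min(\tilde g,r)$.

Put $h'=(1-2\varepsilon)h+\varepsilon(\tilde h_1+\tilde h_2)$. Both functions $h'\pm\varepsilon\tilde g$ are convex combinations of weights, so $h'$ is adapted to $\psi$. Finally $|h'-h|\le5\varepsilon s\le\Delta$. ∎

The square root enters in the next lemma: among $\sqrt N$ well-separated levels, one carries rank only of order $\sqrt N$. We need one level that works for all adapted weights at once.

**Lemma 3.2.** *Let $0<\varepsilon\le L^{-20}$. There is a number $1\le S\le C\sqrt N\lambda\log(1/\varepsilon)$ with the following property. If $\psi$ has an adapted weight, there is $t\in(0,S)$ such that, for every $h$ adapted to $\psi$, the commutator $[\chi_{\{\psi<t\}},P]$ is within $3\varepsilon$, in $\|\cdot\|_h$, of a matrix of rank at most $14\sqrt N$.*

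*Proof.* Put
$$w=\log(L/\varepsilon^2),\qquad q=\lceil\log_2N\rceil+1,\qquad J=\lceil\sqrt N\rceil,\qquad S=2J(q+1)w.$$
For a level $t$, let $W_j=\{|\psi-t|<jw\}$ and $X_j=P\chi_{W_j}$. Given an adapted weight $h$, let $r_j$ be the number of singular values of $X_j$ exceeding $\varepsilon$. Let $\mathcal V_j\subset\operatorname{ran}P$ be the span of the corresponding left singular vectors. By (1), $\|(I-\chi_{W_{j+1}})X_j\|_h\le\varepsilon^2$. Hence
$$\|(I-\chi_{W_{j+1}})v\|\le\varepsilon\|v\|\qquad(v\in\mathcal V_j). \tag{2}$$

Fix one adapted weight $h_0$. The $J$ levels $(2i-1)(q+1)w$, $1\le i\le J$, have disjoint sets $W_{q+1}$. Since $J\varepsilon<1$, (2) shows that their spaces $\mathcal V_q$ are linearly independent. Choose among these levels one, $t$, for which the value $r_*$ of $r_q$ for $h_0$ is at most $N/J\le\sqrt N$.

Now let $h$ be any adapted weight, and let $r_j$ and $\mathcal V_j$ refer to $h$. For $1\le j<q$ put
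$$T=P\chi_{W_{j+1}}P,\qquad p(\zeta)=\det(I-\zeta T).$$
The polynomial $p$ does not depend on the weight. In $\|\cdot\|_{h_0}$, the matrix $T$ has norm at most $L^2$ and is within $L\varepsilon$ of rank $r_*$. Thus
$$|p(\zeta)|\le2L^{12r_*}\qquad(|\zeta-1|=L^9).$$
In $\|\cdot\|_h$, it is within $L\varepsilon$ of rank $r_{j+1}$. Also, by (2), $I-\zeta T$ has norm at most $L^{-6}$ on $\mathcal V_j$ when $|\zeta-1|=L^{-9}$. Multiplying singular values gives
$$|p(\zeta)|\le2L^{3r_{j+1}-6r_j}\qquad(|\zeta-1|=L^{-9}).$$

Since $p(0)=1$, the three circles theorem gives $1\le4L^{12r_*+3r_{j+1}-6r_j}$. Therefore $r_j\le\frac12r_{j+1}+2r_*+1$. As $r_q\le N$, iteration yields $r_1\le4\sqrt N+3$.

Finally let $B=\{\psi<t\}$. By (1), $[\chi_B,P]$ is within $\varepsilon^2$ of $[\chi_B,P]\chi_{W_1}=[\chi_B,X_1]$. The latter is within $2\varepsilon$ of rank $2r_1$. ∎

**Proposition 3.3.** *Let $k=\lceil32\log m\rceil+1$, and let $0<\eta<1$ with $\log(1/\eta)$ moderate. There are $1\le\Gamma\le\sqrt N\lambda^C$ and a binary tree of subsets of $M$, with root $M$ and depth at most $k$, in which the children of a node partition it, such that:*

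1. *every leaf has diameter at most $\Gamma$;*
2. *given $h\in H$ and leaves $\ell,\ell'$, there is $h'\in H$ with $|h'-h|\le\Gamma$ for which $[\chi_F,P]$ is within $\eta$, in $\|\cdot\|_{h'}$, of rank at most $\Gamma$, whenever $F$ or its sibling contains $\ell$ or $\ell'$.*

*Proof.* Take $S$ from Lemma 3.2 with $\varepsilon=\min(\eta/(3k),L^{-20})$. Use Lemma 3.1 with $2kS$ in place of $S$, and write the function it provides as $2k\psi$. Starting from $M$, split each node of diameter greater than $\Delta$ by the set $\{\psi<t\}$ of Lemma 3.2. Sizes of nodes that are not leaves decrease by a factor $31/32$ at each step, so the depth is at most $k$.

At most $2k$ cuts are made along the paths to $\ell$ and $\ell'$. For each of them choose a weight within $\Delta$ of $h$ and adapted to its function $2k\psi$. The average $h'$ of these weights is adapted to every one of the functions $\psi$. If there are no cuts, take $h'=h$.

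Each $\chi_F$ in (2) is a product of at most $k$ cut projections or their complements. Lemma 3.2 and the Leibniz rule finish the proof. ∎

## 4. Spaces with local unconditional structure and bounded blocks

We shall diagonalize the compression of a random matrix that is nearly constant on each node of the tree. Put
$$\theta=L^{-20},\qquad\eta=\theta^{2k+5},\qquad\tau_0=\theta^{k+1},\qquad\sigma=\theta\tau_0/m,$$
and take the tree from Proposition 3.3.

For a node $F$ let $\tau_F=\theta^{\operatorname{depth}F}$. Let $\xi_F$ be uniformly distributed on $[\frac34,\frac54]$ or on $[-\frac54,-\frac34]$, with opposite choices for siblings. Put $g_F=\sum_{F'\supset F}\tau_{F'}\xi_{F'}$, where the sum is over nodes.

For $x,y$ in the same leaf, let $\Xi_{xy}=\sigma e^{-d(x,y)}\zeta_{xy}$ with $\zeta_{xy}$ uniform on $[-1,1]$. The other entries of $\Xi$ are zero. All these variables are independent. Define
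$$G=\sum_{\text{leaves }\ell}g_\ell\chi_\ell+\Xi .$$
For every $h\in H$ we have $\|\Xi\|_h\le\theta\tau_0$ and $\|G\|_h\le2$. The eigenvalues of $PGP$ on $\operatorname{ran}P$ therefore lie in $\{|z|\le2L\}$.

For a leaf $\ell$, put
$$D_\ell(z)=\chi_\ell+(I-\chi_\ell)(G-z).$$
This matrix does not depend on $\xi_\ell$. Let $R_\ell(z)=PR_\ell(z)P$ be the inverse of $PD_\ell(z)P$ on $\operatorname{ran}P$, when that inverse exists.

**Lemma 4.1.** *There is $\Gamma'\le\sqrt N\lambda^C$ with the following property. Let $\Sigma_\ell$ be the set of $|z|\le2L$ at which $R_\ell(z)$ does not exist or $\sup_h\|R_\ell(z)\|_h>e^{\Gamma'}$. For each leaf $\ell$, with probability at least $1-1/(4m)$, the set $\Sigma_\ell$ has content at most $3m\tau_0$.*

*Proof.* Fix also a leaf $\ell'$. Let $F_0=\ell'$, and let $F_1,\dots,F_{n-1}$ be the siblings of the nodes on the path to $\ell'$. These sets partition $M$, and $n\le k+1$. Put $\tau_i=\tau_{F_i}$ for $i\ge1$, keeping $\tau_0$ as above.

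Let $\chi_i=\chi_{F_i\setminus\ell}$ and $f_i=(G-g_{F_i})\chi_i$. Then $\|f_i\|_h\le3\theta\tau_i$, and the $f_i$ do not depend on $\xi_{F_0},\dots,\xi_{F_{n-1}}$. For $w\in\mathbb C^n$ define
$$D(w)=\chi_\ell+\sum_i(w_i\chi_i+f_i).$$
Thus $D_\ell(z)=D(w(z))$, where $w_i(z)=g_{F_i}-z$.

*An upper bound for a determinant.* Let $\Omega$ be the domain
$$\theta^{1/2}\tau_i<|w_i|<(\theta^{1/2}\tau_i)^{-1}\qquad(0\le i<n).$$
On $\Omega$ we have $|w_i|^{\pm1}\le\omega:=\theta^{-k-2}$. Write $D=D_0(I+f)$, where $D_0=\chi_\ell+\sum w_i\chi_i$ and $f=\sum f_i/w_i$. Then $\|f\|_h\le3L^{-10}$. We have $(PD^{-1}P)(PDP)=P-K$, where
$$K=PD^{-1}[D,P]P=P(I+f)^{-1}[f,P]P+PD^{-1}[D_0,P](I+f)P.$$

Given $h$, take $h'$ from Proposition 3.3 and work in $\|\cdot\|_{h'}$. The first term on the right has norm at most $12L^{-7}\le1/(4m)$. The second has norm at most $8L^3\omega^2$. It is within $4L^2(n+2)\omega^2\eta\le1/(4m)$ of rank $(n+1)\Gamma$. The singular values of $K$ consequently satisfy
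$$\prod_i(1+s_i(K))\le e^{\gamma_1},\qquad\gamma_1=\Gamma\lambda^C.$$

Thus $\Phi(w)=\det(I-K(w))$ is holomorphic on $\Omega$, independent of $h$, and bounded by $e^{\gamma_1}$. At $w=(1,\dots,1)$ the second term of $K$ vanishes, so $|\Phi|\ge1/2$ there.

If $\Phi(w)\ne0$, then $\|(I-K)^{-1}\|_{h'}\le e^{\gamma_1}/|\Phi(w)|$. In that case $(I-K)^{-1}PD^{-1}P$ inverts $PDP$ on $\operatorname{ran}P$. Since $|h-h'|\le\Gamma$, we obtain
$$\sup_h\|R_\ell(z)\|_h\le\frac{2L^2\omega\, e^{2\Gamma+\gamma_1}}{|\Phi(w(z))|}\qquad\text{when }w(z)\in\Omega. \tag{3}$$

*A lower bound at a fixed $z$.* Call $w$ *admissible* if $\tau_i/2\le|w_i|\le3L$ for all $i$, and put $r=\tau_0/100$. The polydisc of radius $10r$ about an admissible point $w^0$ lies in $\Omega$.

Let $\beta=\log(1/(\theta^{1/2}\tau_0))$, which is moderate. With principal logarithms, $|\log w_i^0|\le\log(1/(\theta^{1/2}\tau_i))-1$. Hence the function
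$$\zeta\mapsto\Phi\big((e^{\zeta\log w_i^0})_i\big)$$
is defined for $|\zeta|<1+1/\beta$, and its modulus at $0$ is at least $1/2$. Apply Lemma 2.2(a), with $t$ and $1/\tau$ moderate, near $\zeta=1$. This gives $w^1$ with $|w^1-w^0|_\infty\le r$ and $|\Phi(w^1)|\ge e^{-\gamma_2}$, where $\gamma_2=\gamma_1\lambda^C$. By Lemma 2.2(b), $|\Phi|\ge e^{-C\gamma_2t}$ on $w^0+[-r,r]^n$ outside a set of measure $(Cr)^ne^{-t}$.

Fix $z$, and condition on all variables except the $\xi_{F_i}$. Then $w(z)$ has density at most $(2\theta^{-k})^n$ on a box of side at most one in a translate of $\mathbb R^n$. The admissible points of that box are covered by $(2/r)^n$ cubes of the kind just considered. Therefore
$$\mathbb P\big(w(z)\text{ is admissible and }|\Phi(w(z))|<e^{-C\gamma_2t}\big)\le(C\theta^{-k})^ne^{-t}. \tag{4}$$

*Varying $z$.* Take an $r$-net $\mathcal N$ of $\{|z|\le2L\}$ with $\log|\mathcal N|$ moderate. Choose a moderate $t$ in (4) so that, with probability at least $1-1/(4m)$, the event in (4) occurs for no $z_0\in\mathcal N$ and no $\ell'$. Assume this is so.

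Suppose $z_0\in\mathcal N$ is at distance at least $\tau_0$ from $g_{\ell''}$ for every leaf $\ell''$. Descend the tree, always choosing the child $F$ for which $g_F$ is nearer to $z_0$. The values at two siblings differ by at least $\frac32\tau_F$, so we reach a leaf $\ell'$ for which $w(z_0)$ is admissible.

Apply Lemma 2.2(a) to $z\mapsto\Phi(w(z))$ on $|z-z_0|<10r$. It gives $|\Phi(w(z))|\ge\exp(-\gamma_2\lambda^C)$ on $|z-z_0|\le r$, outside a set of content $\tau_0/|\mathcal N|$. By (3), for a suitable $\Gamma'$, the set $\Sigma_\ell$ is covered by these exceptional sets and the discs of radius $2\tau_0$ about the points $g_{\ell''}$. ∎

**Proposition 4.2.** *There are rank-one idempotents $Q_1,\dots,Q_N\in\mathcal L(E)$ with $Q_iQ_j=0$ for $i\ne j$, $\sum_jQ_j=I$, and $\|Q_j\|\le\exp(\sqrt N\lambda^C)$.*

*Proof.* The polynomial $p(g)=\det\sum_xg_xA_x$ is nonzero and has degree at most one in each variable. It is therefore squarefree, and so is $p((g_x-z)_x)$, whose leading coefficient in $z$ is $\pm1$. Thus $PGP$ has simple spectrum on $\operatorname{ran}P$ for some diagonal matrix $G$. Since our random $G$ has a density on the real matrices that are block diagonal over the leaves, its compression has simple spectrum almost surely. Extend the spectral projections $Q_\mu$ by zero on $\ker P$.

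Let $\mathcal G_\ell$ be the event that $\Sigma_\ell$ has content at most $3m\tau_0$. Neither this event nor $\Sigma_\ell$ depends on $\xi_\ell$. Lemma 2.3 in the variable $\xi_\ell$ gives
$$\mathbb E\Big(1_{\mathcal G_\ell}\sum_{\mu\in\Sigma_\ell}|\operatorname{tr}\chi_\ell Q_\mu|\Big)\le24N^2m\theta .$$
For $x,y$ in the same leaf, Lemma 2.3 in the variable $\zeta_{xy}$ gives
$$\mathbb E\sum_\mu\sigma e^{-d(x,y)}|(Q_\mu)_{yx}|\le4N^2L .$$

By Lemma 4.1 and Markov's inequality, we can choose $G$ so that the following hold for all eigenvalues $\mu$ and all leaves $\ell$:

- if $|\operatorname{tr}\chi_\ell Q_\mu|\ge1/m$, then $\mu\notin\Sigma_\ell$;
- $|(Q_\mu)_{yx}|\le L^6\sigma^{-1}e^{d(x,y)}$ for $x,y\in\ell$.

Leaves have diameter at most $\Gamma$, so the second property implies
$$\|\chi_\ell Q_\mu\chi_\ell\|_h\le L^7\sigma^{-1}e^\Gamma\qquad(h\in H).$$

Fix $\mu$ and write $Q=Q_\mu$. As $\operatorname{tr}Q=1$, some leaf $\ell$ has $|\operatorname{tr}\chi_\ell Q|\ge1/m$. Put $R=R_\ell(\mu)$ and
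$$Y=D_\ell(\mu)-(G-\mu)=\chi_\ell(I-G+\mu)\chi_\ell .$$
The eigenvalue equations give $Q=RYQ=QYR$. Hence
$$Q=RY(\chi_\ell Q\chi_\ell)YR,$$
and $\sup_h\|Q\|_h\le\exp(\sqrt N\lambda^C)$. In the complex case (1) completes the proof.

In the real case $PGP$ is real. For each pair of nonreal eigenvalues, $Q=Q_\mu+Q_{\bar\mu}$ is a real idempotent of rank two. Some $x$ satisfies $|\operatorname{tr}Q\chi_{\{x\}}Q|\ge2/m$. Dividing $Q\chi_{\{x\}}Q$ by its trace gives a real rank-one idempotent $Q'$ with $\|Q'\|_h\le m\|Q\|_h^2$. Replace the pair by $Q'$ and $Q-Q'$, and apply (1). ∎

**Theorem 4.3.** *Let $X$ be a real or complex Banach space with $\operatorname{lust}X\le\Lambda$ and a 1-UFDD $(E_n)$ such that $\dim E_n\le N$. Then the blocks have bases whose union is an unconditional basis of $X$ with constant at most*
$$\exp\big(C\sqrt N\log^C(3N\Lambda)\big).$$

*Proof.* Fix $j$ and apply Lemma 2.1 with $2\Lambda$. In each of $E_1,\dots,E_j$ apply Proposition 4.2 with $L=100N^4\Lambda$. We obtain complete systems $(Q_{ni})_i$ of rank-one idempotents with
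$$\Big\|\bigoplus_{n\le j}\sum_i\alpha_{ni}Q_{ni}\Big\|\le2N\exp(\sqrt N\lambda^C)\qquad(|\alpha_{ni}|\le1).$$
Let $j\to\infty$ along a diagonal subsequence on which each $Q_{ni}$ converges. Choose a nonzero vector in the range of each limit. ∎

## 5. An example

The notation of this section is independent of that of Sections 3 and 4. Put $(\nu,s)=(2,2)$ for complex scalars and $(\nu,s)=(4,8)$ for real scalars. We begin with the standard lattice Dirac projection; compare [13].

**Lemma 5.1.** *There is a real-analytic map $p$ from $\mathbb T^\nu$ to the orthogonal projections of rank $s/2$ on $\mathbb C^s$ such that $\int\operatorname{tr}(p\,(dp)^\nu)\ne0$. When $\nu=4$, its Fourier coefficients are real matrices.*

*Proof.* We use anticommuting Hermitian involutions $\Gamma_0,\dots,\Gamma_\nu$ whose product is a nonzero scalar. For $\nu=2$ take the Pauli matrices. For $\nu=4$ take anticommuting real skew-symmetric $8\times8$ matrices $J_1,\dots,J_4$ with $J_j^2=-I$, such as left multiplications by four imaginary octonion units. Put $\Gamma_j=iJ_j$ and $\Gamma_0=J_1J_2J_3J_4$.

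Let $y(t)\in S^\nu$ be the normalization of the nonvanishing vector
$$\Big(\nu-1-\sum_j\cos t_j,\ \sin t_1,\dots,\sin t_\nu\Big),$$
and set $p=\frac12(I+\sum_jy_j\Gamma_j)$.

The only preimage of $(-1,0,\dots,0)$ under $y$ is the regular point $t=0$, so $y$ has degree $\pm1$. The anticommutation relations show that $\operatorname{tr}(p(dp)^\nu)$ is a nonzero constant multiple of the pull-back of the volume form of $S^\nu$. For $\nu=4$ we also have $p(-t)=\overline{p(t)}$. ∎

Let $L$ be a large integer, and give $M=(\mathbb Z/L\mathbb Z)^\nu$ its maximum metric $|x-y|$. Put
$$P_{xy}=\sum_{z\equiv x-y\ (\mathrm{mod}\ L)}\hat p(z).$$
The discrete Fourier transform shows that $P$ is an orthogonal projection of rank $sL^\nu/2$ on $\ell_2(M;\ell_2^s)$. Analyticity gives $\|P_{xy}\|\le Ce^{-c|x-y|}$.

Let $\phi_1,\dots,\phi_{2\nu}$ be the functions $\frac L{2\pi}\cos(2\pi x_j/L)$ and $\frac L{2\pi}\sin(2\pi x_j/L)$. Then
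$$\tfrac13|x-y|\le\max_i|\phi_i(x)-\phi_i(y)|\le|x-y|.$$
Fix a small absolute constant $\tau>0$. For $0<\vartheta\le1$ and a large integer $n$, define
$$\frac1{p_i(x)}=\frac12-\vartheta\Big(\frac i{8\nu}+\frac{\tau\phi_i(x)}{\log n}\Big),\qquad\frac1{q_i}=\frac12-\vartheta\frac{2i-1}{16\nu}.$$
We always take $n$ so large that $\tau|\phi_i|/\log n<1/(16\nu)$. Then $2<q_i<p_i(x)<q_{i+1}$ and $1/p_i(x)>\frac12-\vartheta/3$.

Set
$$V_x=\ell_2^s\big(\ell_{p_1(x)}^n(\cdots(\ell^n_{p_{2\nu}(x)})\cdots)\big),\qquad Y=\Big(\sum_{x\in M}V_x\Big)_{\ell_2}.$$
Every $V_x$ has dimension $D=sn^{2\nu}$. Let $P$ act on $Y$ as $P\otimes I$, and put $X=PY$.

The space $Y$ has a 1-unconditional basis. Fixing the last $2\nu$ indices gives a 1-UFDD of $X$ into $n^{2\nu}$ Euclidean spaces, each of dimension $sL^\nu/2$.

Write $C_q(W)$ for the least constant in the cotype inequality
$$\Big(\sum\|w_j\|^q\Big)^{1/q}\le C_q(W)\,\mathbb E\Big\|\sum\pm w_j\Big\|.$$
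An iterated $\ell_p$-sum with all exponents in $[2,q]$ is $q$-concave with constant one. By Khintchine's inequality it has $C_q\le2$.

**Lemma 5.2.** *We have $\|P\|_{Y\to Y}\le C^\vartheta$. If $S:V_x\to V_y$ and $T:V_y\to V_x$, then*
$$|\operatorname{tr}TS|\le2D\|S\|\|T\|e^{-c\vartheta|x-y|}. \tag{5}$$
*Given $\beta$, if $n$ is large enough in terms of $\vartheta,L,\beta$, then for every $W$ with $C_{q_1}(W)\le\beta$ and all $S:V_x\to W$, $T:W\to V_x$,*
$$|\operatorname{tr}TS|\le D\|S\|\|T\|e^{-L}. \tag{6}$$

*Proof.* For $\vartheta=1$, the identity $V_y\to V_x$ has norm at most $e^{2\nu\tau|x-y|}$. If $\tau$ is small, summing the exponentially decreasing diagonals of $P$ gives $\|P\|\le C$. For $\vartheta=0$ the space is Euclidean and $\|P\|=1$. Complex interpolation of mixed-norm spaces gives $\|P\|\le C^\vartheta$. In the real case we apply this to the complex mixed-norm spaces and restrict.

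Next, we claim that
$$1\le\frac{C_{q_i}(V_x)}{\prod_{l\ge i}n^{1/q_i-1/p_l(x)}}\le2.$$
For the lower bound, use the unit vectors in which only the indices $l\ge i$ vary. For the upper bound, replace the exponents $p_l(x)$, $l\ge i$, by $q_i$.

The product equals a number independent of $x$ times $\exp(\vartheta\tau\sum_{l\ge i}\phi_l(x))$. So for some $i$, the constants $C_{q_i}(V_x)$ and $C_{q_i}(V_y)$ differ by a factor of at least $\frac12e^{c\vartheta|x-y|}$.

We now use the usual trace argument for spaces with enough symmetries. Sign changes and permutations of each index are isometries of $V_x$. Averaging the conjugates of $TS$ over this group gives $(\operatorname{tr}TS/D)I$. If $TS$ factors through $W$, the cotype inequality therefore yields
$$|\operatorname{tr}TS|\le D\|S\|\|T\|\,C_q(W)/C_q(V_x).$$
This proves (5), after interchanging $x$ and $y$ if necessary. It also proves (6), because $C_{q_1}(V_x)\to\infty$ as $n\to\infty$. ∎

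The alternating sum used next is a version of the real-space formula for the Chern number; compare Kitaev [8].

**Proposition 5.3.** *Suppose $L$ exceeds an absolute constant and $n$ is large enough in terms of $\vartheta,L,\beta$. Then every finite-dimensional $W$ with $C_{q_1}(W)\le\beta$ satisfies*
$$\operatorname{ubc}(X\oplus_2W)\ge L^{-C}e^{c\vartheta L}.$$

*Proof.* Let $(f_j)$ be a basis of $X\oplus_2W$ with unconditional constant $u$. Adjoin a point $\infty$ to $M$ and put $V_\infty=W$. For $x\in M$, let $a_x$ equal $P\chi_xP$ on $X$ and zero on $W$, where $\chi_x$ projects $Y$ onto $V_x$. Let $a_\infty$ be the projection onto $W$. Then $\sum_xa_x=I$.

For each $j$ choose $x(j)$ with $|f_j^*(a_{x(j)}f_j)|\ge(L^\nu+1)^{-1}$, and set
$$b_x=\sum_{x(j)=x}f_j^*\otimes f_j .$$
These are mutually annihilating idempotents with sum $I$. If $S_\epsilon$ denotes a change of signs of the basis, then
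$$b_x=\operatorname{Ave}_\epsilon S_\epsilon a_xS_\epsilon T_x,$$
where $T_x$ is diagonal with entries of modulus at most $L^\nu+1$. Thus both $a_x$ and $b_x$ are averages of operators factoring through $V_x$, with product of norms at most $\Theta=Cu^2L^\nu$.

For $x_0,\dots,x_\nu\in M$ of diameter less than $L/4$, lift the points isometrically to $\mathbb Z^\nu$ and put
$$\omega(x_0,\dots,x_\nu)=\det(x_1-x_0,\dots,x_\nu-x_0).$$
Put $\omega=0$ on all other tuples, including those containing $\infty$. The function $\omega$ is alternating. Its coboundary
$$\delta\omega(x_0,\dots,x_{\nu+1})=\sum_i(-1)^i\omega(x_0,\dots,\widehat{x_i},\dots,x_{\nu+1})$$
is bounded by $CL^\nu$. It vanishes unless the tuple contains two points of $M$ at distance at least $L/4$, or contains both $\infty$ and a point of $M$.

For families $e^i=(e^i_x)_x$ of operators, define
$$\langle e^0,\dots,e^\nu\rangle=\sum_{x_0,\dots,x_\nu}\omega(x_0,\dots,x_\nu)\operatorname{tr}(e^0_{x_0}\cdots e^\nu_{x_\nu}).$$
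Since $\nu$ is even, this expression is invariant under cyclic permutations. Clearly $\langle b,\dots,b\rangle=0$.

On the other hand, translation invariance and dominated convergence show that $\langle a,\dots,a\rangle/(n^{2\nu}L^\nu)$ tends, as $L\to\infty$, to
$$\sum_{z_1,\dots,z_\nu\in\mathbb Z^\nu}\det(z_1,\dots,z_\nu)\operatorname{tr}\Big(\hat p(z_1)\cdots\hat p(z_\nu)\,\hat p\big(-\textstyle\sum_i z_i\big)\Big)=(2\pi i)^{-\nu}\int\operatorname{tr}\big(p(dp)^\nu\big).$$
The quotient does not depend on $n$, $\vartheta$ or $W$. Hence $|\langle a,\dots,a\rangle|\ge cD$ for large $L$.

Put $g=(1-t)a+tb$ for $0\le t\le1$, and let $e$ be either $a$ or $b$. Both $g$ and $e$ have sum $I$, so
$$\langle g,\dots,g\rangle-\langle e,g,\dots,g\rangle=\sum\delta\omega(x_0,\dots,x_{\nu+1})\operatorname{tr}(e_{x_0}g_{x_1}\cdots g_{x_{\nu+1}}).$$
In every nonzero term, factor the operators through the spaces $V_{x_i}$ and permute cyclically under the trace. Then (5) or (6) applies. The modulus of the whole sum is therefore at most $L^C\Theta^{\nu+2}De^{-c\vartheta L}$.

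Subtracting the identities for $e=a$ and $e=b$ gives a bound of the same form for
$$\frac d{dt}\langle g,\dots,g\rangle=(\nu+1)\langle b-a,g,\dots,g\rangle .$$
Integration over $[0,1]$ yields $cD\le L^C\Theta^{\nu+2}De^{-c\vartheta L}$, which is the required lower bound for $u$. ∎

**Theorem 5.4.** *For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that the following holds for all large $N$. There is a finite-dimensional space which is $(1+\varepsilon)$-complemented in a space with a 1-unconditional basis, has a 1-UFDD into $N$-dimensional Euclidean spaces, and has*
$$\operatorname{ubc}\ge\exp(c_\varepsilon N^{1/2})\ \ \text{over }\mathbb C,\qquad \operatorname{ubc}\ge\exp(c_\varepsilon N^{1/4})\ \ \text{over }\mathbb R.$$

*Proof.* Choose $\vartheta$ with $C^\vartheta\le1+\varepsilon$, and take the largest $L$ with $sL^\nu/2\le N$. Add Euclidean coordinates to bring each block of $X$ up to dimension $N$. The added space $W$ has $C_{q_1}(W)\le2$, so Proposition 5.3 applies. ∎

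Recall that a space has l.u.st. in the sense of Dubinsky, Pełczyński and Rosenthal (DPR) if its finite-dimensional subspaces are contained in finite-dimensional subspaces with uniformly bounded $\operatorname{ubc}$. Every space isomorphic to a Banach lattice has this property; see [2]. In particular, so does every space with an unconditional basis.

**Theorem 5.5.** *For a sequence $(d_n)$ of positive integers, and over either field, the following are equivalent:*

1. *$\sup_n d_n<\infty$;*
2. *every Banach space with l.u.st. and a UFDD satisfying $\dim E_n=d_n$ has an unconditional basis.*

*If $(d_n)$ is unbounded and $\varepsilon>0$, the counterexample can be taken superreflexive and $(1+\varepsilon)$-complemented in a space with a 1-unconditional basis, with a 1-UFDD of Euclidean blocks. It fails DPR-l.u.st., and so is not isomorphic to any Banach lattice.*

*Proof.* That (1) implies (2) is the Casazza–Kalton theorem, or Theorem 4.3.

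Suppose $(d_n)$ is unbounded. Choose $\vartheta_1$ with $C^{\vartheta_1}\le1+\varepsilon$, and put $\vartheta_{j+1}=\vartheta_j/(16\nu)$. Choose $L_j$ so that the bound in Proposition 5.3, with parameters $\vartheta_j,L_j$, is at least $j$.

Construct $X_j\subset Y_j$ inductively. Let $\beta_j$ be twice the Banach–Mazur distance of $(\sum_{i<j}Y_i)_{\ell_2}$ from a Euclidean space, with $\beta_1=2$. Take $n_j$ large enough for $\vartheta_j,L_j,\beta_j$.

Assign to the finitely many blocks of each $X_j$ distinct, previously unused indices $n$ with $d_n\ge sL_j^\nu/2$. Add Euclidean coordinates to bring these blocks up to dimension $d_n$, and use Euclidean blocks for all remaining indices. We obtain
$$Z=\Big(\sum_jX_j\Big)_{\ell_2}\oplus_2H\ \subset\ \Big(\sum_jY_j\Big)_{\ell_2}\oplus_2H,$$
where $H$ is a Hilbert space. The subspace $Z$ is $(1+\varepsilon)$-complemented and has the required decomposition. The larger space has a 1-unconditional basis and is 2-convex and 6-concave, so it is superreflexive.

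Write $Z=X_j\oplus_2Z_j$, and let $q$ be the exponent $q_1$ used at stage $j$. All exponents used at later stages lie in $[2,q]$. Hence $C_q(Z_j)\le\beta_j$.

Any finite-dimensional $F$ with $X_j\subset F\subset Z$ has the form $X_j\oplus_2(F\cap Z_j)$. Proposition 5.3 gives $\operatorname{ubc}F\ge j$. Thus $Z$ fails DPR-l.u.st. ∎

**Remarks.** In the complex case $\varepsilon$ cannot be zero in Theorems 5.4 and 5.5. Kalton and Wood [7] proved that a 1-complemented subspace of a complex space with a 1-unconditional basis again has such a basis.

In the real case our estimates place $\log U(N,\Lambda)$ between $c_\Lambda N^{1/4}$ and $N^{1/2+o(1)}$. The loss in the example arises because a projection with real Fourier coefficients on $\mathbb T^2$ has Chern number zero. We do not know the correct real exponent, nor whether the logarithmic factor in Theorem 4.3 is needed for fixed $\Lambda$.
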